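# The transition threshold for monotone shear flows in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that spectrally stable monotone shear flows of the Navier–Stokes equations on $\mathbb T\times\mathbb R\times\mathbb T$ are stable under Sobolev perturbations of size $c\nu$. This is the threshold that Wei and Zhang proved for Couette flow and conjectured for monotone flows. Only the streamwise rolls need to be this small: the streaks may have size $c$, and the $x$-dependent part may have size $\nu^\gamma$ for any $\gamma>2/3$. We also describe the solution for larger rolls, which had been done only for Gevrey perturbations of Couette flow. The proof removes the nonlocal term by a wave operator that does not move frequencies far, following Masmoudi and Zhao.

## 1. Introduction

Consider
$$\partial_tv+v\cdot\nabla v+\nabla P=\nu\Delta v+\mathsf f,\qquad \operatorname{div}v=0,\qquad (x,y,z)\in\mathbb T\times\mathbb R\times\mathbb T, \tag{1.1}$$
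where $\mathbb T=\mathbb R/2\pi\mathbb Z$. The transition threshold problem [TTRD] asks for which $\gamma$ a laminar flow is stable under perturbations of size $\nu^\gamma$.

We write $\bar u$ for the $x$-average of $u$, and set $u_\neq=u-\bar u$ and $u^\perp=(u^2,u^3)$. The parts $\bar u^1$, $\bar u^\perp$ and $u_\neq$ of a perturbation are its *streak*, *rolls* and *waves*.

### Previous results

For Couette flow $(y,0,0)$ the following is known.

- Bedrossian, Germain and Masmoudi proved stability for perturbations of size $c\nu$ in Gevrey classes [BGM2] and of size $c\nu^{3/2}$ in Sobolev spaces [BGM1].
- Wei and Zhang [WZ1] proved stability for size $c\nu$ in $H^2$. This was extended to a channel [CWZ] and, under a low-frequency condition, to $\mathbb T\times\mathbb R^2$ [CYY].
- For Gevrey data of size $\epsilon\le\nu^{2/3+}$, the solution follows an $x$-independent flow until time $c/\epsilon$ [BGM3].

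Wei and Zhang conjectured that the threshold exponent is at most $1$ for monotone flows [WZ1, third remark after Theorem 1.1]. To my knowledge, thresholds for general monotone flows have been obtained only in two dimensions [LZ1, BH, LSZ].

### Results

We perturb an $x$-independent solution of (1.1) of the form
$$v_*=\big(V_*(\nu t,y,z),\ \nu w_*(\nu t,y,z)\big).$$
The scalar $V_*(\tau,y,z)$ and the planar field $w_*(\tau,y,z)$ do not depend on $\nu$. The force $\mathsf f$ is independent of $x$, is not perturbed, and may be zero.

For $V(y,z)$ with $V_y>0$, put $\kappa=V_z/V_y$. On functions with zero $x$-average define
$$BQ=(V_{zz}-V_{yy}-2\kappa V_{yz})\Delta^{-1}Q-2(2\nabla\kappa\cdot\nabla+\Delta\kappa)\,\partial_z\Delta^{-1}(V_y\Delta^{-1}Q), \tag{1.2}$$
$$\mathfrak S(V)=\sup_{\operatorname{Im}c>0}\big\|(I+B(V-c)^{-1})^{-1}\big\|_{H^1_\neq\to H^1_\neq}.$$
If $V=U(y)$, then $V+B=U-U''\Delta^{-1}$ is the Rayleigh operator. Finiteness of $\mathfrak S$ expresses inviscid spectral stability; see Lemma 4. We assume:

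- **(H1)** $\partial_yV_*\ge c_0>0$, and $\nabla V_*$, $\partial_\tau V_*$, $w_*$ are bounded together with all their derivatives.
- **(H2)** $\int_0^\infty(\|\partial_zV_*\|_{L^\infty}^2+\|\nabla w_*\|_{L^\infty}^2)\,d\tau<\infty$.
- **(H3)** $\sup_{\tau\ge0}\mathfrak S(V_*(\tau))<\infty$.

Let $d=v-v_*$ and $d_0=d(0)$.

**Theorem 1.** *There is an absolute integer $N$ with the following property. Assume (H1)–(H3). There are $a,C>0$ such that, for all $\gamma\in(\frac23,1]$ and $\alpha\in(0,\gamma-\frac23)$, there are $\nu_0,c>0$ for which the following holds.*

*Let $\nu\le\nu_0$, and let $d_0$ be divergence free with*
$$\|\bar d_0^1\|_{H^N}\le a,\qquad r:=\|\bar d_0^\perp\|_{H^N}\le\nu^\gamma,\qquad \|d_{0,\neq}\|_{H^N}\le\nu^\gamma .$$
*Put $T_*=\infty$ if $r\le a\nu$, and $T_*=a/r$ otherwise. Then the strong solution exists on $[0,T_*)$ and satisfies*
$$\|v_\neq(t)\|_{L^2}+\langle t\rangle\|v_\neq\cdot\nabla\bar v^1(t)\|_{L^2}\le\nu^{\gamma-\alpha}e^{-c\nu^{1/3}t}. \tag{1.3}$$

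*(i) If $r\le a\nu$, then for all $t\ge0$*
$$\|\bar d^1\|_{H^3}+\nu^{-1}\|\bar d^\perp\|_{H^3}\le C\big(\|\bar d_0^1\|_{H^N}+r/\nu+\nu^{2\gamma-4/3-\alpha}\big).$$

*(ii) If $r>a\nu$, then for $t<T_*$*
$$\|\bar d^1\|_{H^3}\le Ca,\qquad \|\bar d^\perp\|_{H^3}\le Cr,\qquad \|\bar v-v_s\|_{L^2}\le\nu^{2\gamma-4/3-\alpha},$$
*where $v_s$ is the $x$-independent solution of (1.1) with data $\bar v(0)$.*

Call a profile $U(y)$ *spectrally stable* if $U-U''(\partial_y^2-k^2-l^2)^{-1}$ has no eigenvalue in $L^2(\mathbb R)$, embedded or not, for all integers $k\ne0$ and $l$.

**Corollary 2.** *Let $c_0\le U'\le c_0^{-1}$ and $U''\in\bigcap_jH^j(\mathbb R)$. Theorem 1 applies to each of the following flows:*

- *the steady flow $(U,0,0)$, with $\mathsf f=(-\nu U'',0,0)$, if $U$ is spectrally stable;*
- *the unforced flow $(e^{\nu t\partial_y^2}U,0,0)$, if $e^{\tau\partial_y^2}U$ is spectrally stable for every $\tau\ge0$.*

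*In particular, for small $\nu$, every perturbation with $\|d_0\|_{H^N}\le a\nu$ is global, stays $O(a)$ in $L^2$, and satisfies (1.3) with $\gamma=1$. Both spectral hypotheses hold if $U''$ never vanishes, for example if $U=y+\lambda\log(1+e^y)$ with any $\lambda>0$.*

Three conclusions are new.

1. Corollary 2 proves the Wei–Zhang conjecture for these monotone flows, with no closeness to Couette flow. Theorem 1 also covers stable streaks of finite amplitude.
2. Global stability holds for waves of size $\nu^{2/3+}$. Even for Couette flow, the global results above require size $c\nu$.
3. Part (ii) gives the dynamics found in [BGM3] at finite regularity and for general profiles.

The exponent $1$ for the rolls is optimal for staying close to $v_*$; see the end of Section 7. Some spectral hypothesis is needed, since monotone flows can be unstable and can become so under the heat flow [LZ2]. I do not claim that $2/3$ is optimal. The integer $N$ is large, so the $H^2$ regularity of [WZ1] is not recovered, and walls are not treated.

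### Method

Masmoudi and Zhao [MZ] conjugate the Rayleigh operator to a multiplication operator, in coordinates adapted to the flow. They show that the conjugating *wave operator* barely moves frequencies, so that it is compatible with time-dependent Fourier weights. Wave operators were used earlier in [LWZ, WZZ], and a time-dependent one appears in [LZ1].

We construct such an operator for $V+B$. Since $V$ depends on two variables, we use Kato smoothness [K] in place of ODE formulas. The coordinates and the unknown $u^2+\kappa u^3$ come from [WZ1]. Our weights demand more regularity of frequencies that are being unmixed than of those being mixed, in the spirit of [BGM1] and of the escape functions of [FS]. The factor that controls echoes is modelled on [WZ2].

We use the standard local theory: $H^N$ perturbations have unique local solutions, which are smooth for $t>0$ and continue as long as the $H^3$ norm is bounded.

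## 2. Coordinates and weights

Fix $\delta\in(0,\frac13)$ and put $\iota=\nu^{2/3+\delta}$. An $x$-independent divergence-free flow $(V,w)(t,y,z)$ is **$m$-admissible** if at each time
$$V_y\ge c_0/2,\qquad \|\nabla V\|_{C^m}+\mathfrak S(V)\le C_0,\qquad \|V_t\|_{C^m}+\|w\|_{C^m}\le\iota .$$
In Sections 2–4 the flow $(V,w)$ is admissible. Constants may depend on $c_0,C_0,\delta$ and regularity indices, but never on $\nu$ or $t$.

We use the coordinates $(x,Y,Z)=(x,V(t,y,z),z)$. The symbols $\partial_t,\partial_y,\partial_z,\nabla,\Delta$ and the Leray projection $\mathbb P$ keep their physical meaning. Thus $\partial_y=V_y\partial_Y$, $\partial_z=\partial_Z+V_z\partial_Y$, and
$$L:=\partial_t+V\partial_x-\nu\Delta=L_0+V_t\partial_Y-\nu\Delta,\qquad L_0=\partial_t|_Y+Y\partial_x .$$
Fourier transforms and the $L^2$ norm $\|\cdot\|$ refer to $(x,Y,Z)$. The frequency is $\xi=(k,\eta,l)$, and $K=(k^2+l^2)^{1/2}$. We identify functions of $\xi$ with Fourier multipliers. Sobolev norms in the two coordinate systems are equivalent.

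Let $\operatorname{div}u=0$, $q=u\cdot\nabla V$ and $\zeta=(\partial_YV_y,\partial_YV_z)$. The chain rule gives
$$\partial_xu^1+\partial_Yq+\partial_Zu^3=\zeta\cdot u^\perp, \tag{2.1}$$
$$u\cdot\nabla f=\partial_x(u^1f)+\partial_Y(qf)+\partial_Z(u^3f)-(\zeta\cdot u^\perp)f. \tag{2.2}$$

### Operators that do not move frequencies far

All operators below commute with translations in $x$. Let $\tau_b$, $b\in\mathbb R^2$, denote translation in $(Y,Z)$. Let $\mathcal S^m$ be the space of bounded operators $T$ on $L^2$ for which $b\mapsto\tau_bT\tau_b^{-1}$ is $C^m$ in operator norm, with the corresponding norm.

This space is an algebra. It contains bounded Fourier multipliers and multiplication by functions in $C_b^{m+1}$. If $T\in\mathcal S^m$ is invertible on $L^2$, then $T^{-1}\in\mathcal S^m$, with a bound depending only on $\|T\|_{\mathcal S^m}$ and $\|T^{-1}\|$.

For $R\ge1$ and an integer $n\ge1$, call a positive weight $\mathfrak m$ **$(n,R)$-tempered** if
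$$\mathfrak m(\xi)\le(1+|\xi-\xi'|/R)^n\,\mathfrak m(\xi')\qquad\text{whenever }k=k'.$$
*Tempered* means $(n,1)$-tempered for a fixed $n$. Sums, products and real powers of such weights are of the same kind, with a new $n$. A weight that is at least $R$ and $n$-Lipschitz in $(\eta,l)$ is $(n,R)$-tempered.

**Lemma 1.** *If $\mathfrak m$ is $(n,R)$-tempered, then $\|\mathfrak mT\mathfrak m^{-1}-T\|\le C_nR^{-1}\|T\|_{\mathcal S^{n+3}}$.*

*Proof.* Fix $k$. For $j\in\mathbb Z^2$, let $P_j$ project onto $\{\lfloor\eta\rfloor=j_1,\ l=j_2\}$. Since $\|(\partial_Y-ij_1)P_j\|\le1$,
$$(|j_1-j_1'|-2)\|P_jTP_{j'}\|\le\|P_j[\partial_Y,T]P_{j'}\|,$$
and likewise in $Z$. Iteration gives $\|P_jTP_{j'}\|\lesssim\langle j-j'\rangle^{-n-3}\|T\|_{\mathcal S^{n+3}}$. Moreover
$$|\mathfrak m(k,j)/\mathfrak m(k,j')-1|\lesssim R^{-1}\langle j-j'\rangle^n .$$
Schur's test proves the lemma for the weight $\mathfrak m(k,\lfloor\eta\rfloor,l)$. Its ratio to $\mathfrak m$, and the reciprocal ratio, are $1+O(R^{-1})$. ∎

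Conjugation by $\mathfrak m$ commutes with translations, so it maps $\mathcal S^{m+n+3}$ to $\mathcal S^m$. We say that $T$ has **order $j$** if $T\langle\xi\rangle^{-j}$ is bounded in $\mathcal S^m$ for sufficiently large $m$. Orders add under composition. For tempered $\mathfrak m$,
$$\|\mathfrak mTf\|\lesssim\|\mathfrak m\langle\xi\rangle^jf\|, \tag{2.3}$$
with a constant that depends on $\mathfrak m$ only through $n$.

We use (2.3) constantly. Only finitely many compositions occur, and the exponents $n$ will not depend on $\delta,R,\nu$. Hence the number of derivatives of $V$ that we need does not depend on these parameters either.

On $k\ne0$, the operator $\Delta\langle\xi\rangle^{-2}\in\mathcal S^m$ is boundedly invertible, by equivalence of the $H^2$ norms. Therefore $\Delta^{-1}$ and $B$ have order $-2$.

The projection $\mathbb P$ has order $0$, including on $k=0$. Indeed, write $\nabla=E(\partial_x,\partial_Y,\partial_Z)^T$ and $\Pi=\xi\xi^T/|\xi|^2$. Then $I-\mathbb P$ is the orthogonal projection onto $E\operatorname{Ran}\Pi$ for the density $V_y^{-1}$, so
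$$I-\mathbb P=E\big(\Pi V_y^{-1}E^TE\,\Pi+I-\Pi\big)^{-1}\Pi V_y^{-1}E^T .$$
The operator being inverted is uniformly positive.

Let $\mathcal T=\partial_t-k\partial_\eta$, which is $L_0$ on the Fourier side. Differentiating along the lines $\eta=\eta_0-kt$ gives, for locally Lipschitz weights,
$$\tfrac12\tfrac d{dt}\|\mathfrak mf\|^2=\langle(\mathcal T\log\mathfrak m)\mathfrak mf,\mathfrak mf\rangle+\operatorname{Re}\langle\mathfrak mL_0f,\mathfrak mf\rangle. \tag{2.4}$$

**Lemma 2.** *Let $\mathfrak m$ be $(n,R)$-tempered with $R\ge R_0(n)$, and put $X=\mathfrak mf$. Then*
$$\tfrac12\tfrac d{dt}\|X\|^2+c_1\nu\||\xi|X\|^2\le\langle(\mathcal T\log\mathfrak m)X,X\rangle+C\iota\|\langle\xi\rangle X\|\|X\|+\operatorname{Re}\langle\mathfrak mLf,X\rangle,$$
*with $c_1,C>0$ independent of $R$.*

*Proof.* In the new coordinates $\Delta=\partial_i(a^{ij}\partial_j)+b^j\partial_j$, with $(a^{ij})$ uniformly positive. By Lemma 1, $\mathfrak ma^{ij}\mathfrak m^{-1}=a^{ij}+O(R^{-1})$, which gives the coercive term. The terms $\nu b^j\partial_j$ and $V_t\partial_Y$ are bounded by (2.3). ∎

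## 3. The wave operator

In this section $k\ne0$.

**Lemma 3.** *There is an invertible operator $\mathbb D(t)$ with*
$$\mathbb D(Y+B)=Y\mathbb D,$$
*such that $\mathbb D$, $\mathbb D^{-1}$ and $\iota^{-1}\dot{\mathbb D}$ have order $0$.*

*Proof.* Freeze $t$, and put $\mathsf b=|\xi|B|\xi|$, which has order $0$. For $s\ge0$ define
$$(Jf)(s)=|\xi|^{-1}e^{-isY}f,\qquad (\mathcal K\phi)(s)=\int_0^s|\xi|^{-1}e^{-i(s-s')Y}|\xi|^{-1}\phi(s')\,ds'.$$
The operator $e^{-isY}$ translates $\eta$, and $\int_{\mathbb R}(K^2+(\eta-s)^2)^{-1}ds\le\pi$. Hence $J:L^2\to L^2(\mathbb R_+;L^2)$ is bounded. By Cauchy–Schwarz along the lines $\eta=\eta_0-s$, the operator $\mathcal K$ is bounded on $L^2(\mathbb R_+;L^2)$.

The Laplace transform $\phi\mapsto\int_0^\infty e^{ics}\phi(s)\,ds$ turns $I+i\mathsf b\mathcal K$ into multiplication by
$$|\xi|\big(I+B(Y-c)^{-1}\big)|\xi|^{-1},\qquad\operatorname{Im}c>0 .$$
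Since $\mathfrak S(V)\le C_0$, the Paley–Wiener theorem shows that $I+i\mathsf b\mathcal K$ has a uniformly bounded inverse.

Let $Q(s)=e^{-is(Y+B)}f$ and $\phi(s)=|\xi|BQ(s)$. Duhamel's formula gives $(I+i\mathsf b\mathcal K)\phi=\mathsf bJf$. The function $\phi$ grows at most exponentially, so by uniqueness of Laplace transforms it equals the $L^2$ solution of this equation. Also
$$e^{isY}Q(s)=f-iJ^*(1_{[0,s]}\phi).$$
Thus the group $e^{-is(Y+B)}$ is uniformly bounded for $s\ge0$, and the strong limit
$$\mathbb D=\lim_{s\to\infty}e^{isY}e^{-is(Y+B)}=I-iJ^*(I+i\mathsf b\mathcal K)^{-1}\mathsf bJ \tag{3.1}$$
exists. It intertwines the two groups, and hence their generators.

Since $B$ is real, complex conjugation bounds the group for $s\le0$ as well. It follows that $\|\mathbb Df\|\gtrsim\|f\|$. If $\hat f$ has compact support, then $\|Be^{-isY}f\|=O(s^{-2})$. So $f_+=\lim_{s\to\infty}e^{is(Y+B)}e^{-isY}f$ exists, and $\mathbb Df_+=f$. The range of $\mathbb D$ is closed and dense, so $\mathbb D$ is invertible.

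By (3.1), $\mathbb D$ is a bounded analytic function of $\mathsf b$ on a ball of uniform radius around the given $\mathsf b$. Conjugation by $\tau_b$ adds a real constant to $Y$, which cancels in the limit in (3.1). Therefore
$$\tau_b\,\mathbb D[\mathsf b]\,\tau_b^{-1}=\mathbb D[\tau_b\mathsf b\tau_b^{-1}].$$
Both $\mathsf b$ and $\iota^{-1}\dot{\mathsf b}$ have order $0$. The chain rule gives the same for $\mathbb D$ and $\iota^{-1}\dot{\mathbb D}$. Finally, $\mathcal S^m$ is closed under inversion. ∎

The operator $(Y-c)^{-1}=i\int_0^\infty e^{ics}e^{-isY}ds$ is a convolution in $\eta$ with a kernel bounded by $1$. On the mode $k$, Cauchy–Schwarz gives
$$\|(Y-c)^{-1}\|_{H^j\to H^{-j}}\lesssim|k|^{1-2j},\qquad j>\tfrac12 . \tag{3.2}$$
By dominated convergence, it extends strongly continuously to $\operatorname{Im}c\ge0$. We denote the extension by $(Y-c-i0)^{-1}$.

**Lemma 4.** *Consider profiles with $V_y\ge c_0/2$ and $\|\nabla V\|_{C^m}\le C_0$, for a fixed large $m$.*

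*(a) If $\mathfrak S(V)\le S$ and $\|\tilde V-V\|_{C^m}$ is small in terms of $c_0,C_0,S$, then $\mathfrak S(\tilde V)\lesssim S$.*

*(b) Suppose the derivatives of $V$ of orders $2,\dots,m$ tend to zero as $|y|\to\infty$. Suppose that $\phi+B(Y-c-i0)^{-1}\phi=0$ has no nonzero solution in $H^1_\neq$ for $\operatorname{Im}c\ge0$. Then $\mathfrak S(V)<\infty$.*

*Proof.* (a) Write each operator in its own adapted coordinates. The coefficients, and the derivatives of them that we need, differ by $O(\|\tilde V-V\|_{C^m})$. By the resolvent identity for $\Delta^{-1}$, the same bound holds for $\|\tilde B-B\|_{H^{-1}\to H^1}$. Now use (3.2) and a Neumann series.

(b) For large $|k|$, use (3.2) and a Neumann series. For fixed $k$, the operator $B:H^{-3/4}\to H^1$ is compact, since it is a sum of operators of order $-2$ multiplied by decaying coefficients. By the Fredholm alternative it suffices to bound $I+B(Y-c)^{-1}$ below, uniformly in $c$.

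Suppose instead that $\|\phi_n\|_{H^1}=1$ and $\phi_n+B(Y-c_n)^{-1}\phi_n\to0$. By (3.2) with $j=3/4$ and compactness, a subsequence converges in $H^1$ to some $\phi\ne0$. If $|c_n|\to\infty$, then $(Y-c_n)^{-1}\phi\to0$ in $H^{-1}$, by (3.2) and approximation with compactly supported functions. This forces $\phi=0$. Otherwise a limit point of $(c_n)$ gives an excluded solution. ∎

**Proof of Corollary 2, given Theorem 1.** Conditions (H1) and (H2) are immediate. For (H3), let $U$ be spectrally stable, and let $\phi$ solve the equation in Lemma 4(b). On a mode $(k,l)$ we have $\phi=U''\psi$, where $\psi\in H^1(\mathbb R)$ and
$$\psi''-K^2\psi=(U-c-i0)^{-1}U''\psi .$$
If $c=U(y_c)$ is real, pair with $\psi$ and take imaginary parts. This gives $U''(y_c)|\psi(y_c)|^2=0$, so $\phi(y_c)=0$. Thus $Q=\phi/(U-c)$ is in $L^2$ for every $c$, by Hardy's inequality in the real case. It solves the eigenvalue equation, so $\phi=0$. Hence $\mathfrak S(U)<\infty$.

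In the unforced case, Lemma 4(a) makes this bound locally uniform in $\tau$. For large $\tau$ a Neumann series applies, because $\|e^{\tau\partial_y^2}U''\|_{C^1}\to0$.

Finally, suppose $U''$ never vanishes. The heat flow preserves this property. An eigenfunction $Q=\psi''-K^2\psi$ satisfies
$$\int|\psi'|^2+K^2|\psi|^2+\frac{U''|\psi|^2}{U-c}\,dy=0 .$$
For nonreal $c$, the imaginary part gives $\psi=0$. For real $c$, the condition $Q\in L^2$ forces $\psi(y_c)=0$. Integration by parts then turns the identity into $\int|\psi'-U'\psi/(U-c)|^2+K^2|\psi|^2=0$. ∎

## 4. The linear estimate

For fields with zero $x$-average, consider
$$Lu+(u\cdot\nabla V)e_1+w\cdot\nabla u+u\cdot\nabla w+\nabla P=F,\qquad\operatorname{div}u=0, \tag{4.1}$$
where $w$ is identified with $(0,w)$.

### The weights

Fix an integer $\sigma\ge0$. A large constant $R$ will be chosen independently of $\nu$. Put
$$\Lambda=\nu^{-1/3-\delta},\quad\Lambda_k=\Lambda|k|^{1/3},\quad s=\eta\operatorname{sgn}k,\quad K_R=(R^2+K^2)^{1/2},\quad\rho=(K_R^2+\eta^2)^{1/2}.$$
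Let $\varphi=\min(s,\Lambda_k^2/s)$ for $s>0$, and $\varphi=0$ for $s\le0$. Let $\tilde s$ be the point of $[-\Lambda_k,\Lambda_k]$ nearest to $s$. Let $\Phi(p)=\int_0^p\langle p'\rangle^{-1-\delta}dp'$. Define
$$A=(K_R^2+(\eta+kt)^2)^{\sigma/2},\qquad h=(K_R^2+\varphi^2)^{1/2},\qquad\beta=\exp\big(\delta\operatorname{arsinh}(\tilde s/K_R)\big),$$
$$g=\exp\Big(\delta\sum_{n\in\mathbb Z}\frac{\operatorname{sgn}(k-n)}{\langle n\rangle^3}\,\Phi\Big(\frac{\eta+nt}R\Big)\Big),\qquad\Upsilon=\sum_{n\in\mathbb Z}\frac{|k-n|}{\langle n\rangle^3\langle\eta+nt\rangle^{1+\delta}},$$
and
$$M=A\beta gh,\qquad\mu=\frac M{K_R\,\rho},\qquad\tilde\mu=\rho^{-\delta/2}\mu .$$

These three weights are $(n,R)$-tempered, with $n$ depending only on $\sigma$. Indeed:

- $K_R$, $\rho$, $h$ and $(K_R^2+(\eta+kt)^2)^{1/2}$ are $1$-Lipschitz in $(\eta,l)$ and at least $R$.
- $\beta^{1/\delta}$ is the quotient of the two weights $(K_R^2+\tilde s_\pm^2)^{1/2}+\tilde s_\pm$, where $\tilde s_\pm=\max(\pm\tilde s,0)$. These are $2$-Lipschitz and at least $R$.
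- $|\log g|\le C$ and $|\partial_\eta\log g|\le C/R$, with $C$ absolute.

We also have
$$\beta^{\pm1}\le(3\Lambda)^\delta,\qquad\varphi\le|\eta|,\qquad\varphi|\eta|\le\Lambda^2|k|. \tag{4.2}$$

We claim that, almost everywhere,
$$\mathcal T\log M,\ \ \mathcal T\log\mu\ \le-\frac{\delta|k|}\rho-\frac\delta R\Upsilon+3\nu^{1+3\delta}\eta^2,\qquad\mathcal T\log\tilde\mu\le-\frac{\delta|k|}{2\rho}+3\nu^{1+3\delta}\eta^2. \tag{4.3}$$
First, $\mathcal TA=0$, $\mathcal Ts=-|k|$ and $\mathcal T\log g\le-\delta\Upsilon/R$. For $|s|<\Lambda_k$, both $h$ and $h/\rho$ are nondecreasing in $s$, and $\mathcal T\log\beta=-\delta|k|/\rho$. For $|s|>\Lambda_k$, we have $\mathcal T\beta=0$, and each of $|\mathcal T\log h|$, $|\mathcal T\log\rho|$, $|k|/\rho$ is at most $|k|/|\eta|\le\nu^{1+3\delta}\eta^2$. This proves the bounds for $M$ and $\mu$. The bound for $\tilde\mu$ follows from $|\mathcal T\log\rho|\le|k|/\rho$.

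Finally set
$$\Theta=\operatorname{diag}(|k|/K,1,1),\qquad\mathbf M=M\Theta,$$
$$\mathfrak d_0^2=\nu|\xi|^2+\frac{|k|}{|\xi|}+\Upsilon,\qquad\mathfrak d^2=\mathfrak d_0^2+\langle t\rangle^{-1-\delta}.$$
Both $\mathfrak d_0$ and $\mathfrak d$ are tempered. Since $|k|\ge1$,
$$\nu|\xi|^2+|k|/|\xi|\gtrsim\nu^{1/3}+\nu^{2/3}|\xi|. \tag{4.4}$$

**Proposition 5.** *For each $\sigma$ there is an integer $m_\sigma$, depending only on $\sigma$, with the following property. There are $R,c_*>0$ such that, for small $\nu$, every $m_\sigma$-admissible flow on $[0,T]$ and every solution $u\in C([0,T];H^{\sigma+5})$ of (4.1) satisfy*
$$\|u\|_{\mathcal X}:=\|\mathsf e\mathbf Mu\|_{L^\infty L^2}+\|\mathsf e\,\mathfrak d\mathbf Mu\|_{L^2L^2}\le C_1\big(\|u(0)\|_{H^{\sigma+2}}+\|\mathsf e\,\mathfrak d^{-1}\mathbf MF\|_{L^2L^2}\big).$$
*Here $\mathsf e(t)=\exp(c_*\nu^{1/3}t)$, and $c_*$ may be decreased.*

*Proof.* **Step 1: equations.** Put $G=\mathbb P(F-w\cdot\nabla u-u\cdot\nabla w)$ and $W=u^2+\kappa u^3$. Then
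$$Lu+V_yWe_1+\nabla p=G,\qquad\Delta p=-2V_y\partial_xW .$$
Consequently
$$LW+(\partial_y+\kappa\partial_z)p=G^2+\kappa G^3+S,\qquad S=(\kappa_t-\nu\Delta\kappa)u^3-2\nu\nabla\kappa\cdot\nabla u^3 .$$
Apply $\Delta$, using
$$\Delta LW=L\Delta W+\Delta V\,\partial_xW+2\nabla V\cdot\nabla\partial_xW,$$
$$\Delta(\partial_y+\kappa\partial_z)p=-2\nabla V\cdot\nabla\partial_xW-2(V_{yy}+\kappa V_{yz})\partial_xW+(2\nabla\kappa\cdot\nabla+\Delta\kappa)\partial_zp .$$
With $Q=\Delta W$ we obtain
$$LQ+\partial_xBQ=\Delta(G^2+\kappa G^3)+\Delta S, \tag{4.5}$$
$$Lu^3=2\partial_x\partial_z\Delta^{-1}(V_y\Delta^{-1}Q)+G^3. \tag{4.6}$$
The wave operator removes $B$ from (4.5):
$$L_0\mathbb DQ=\dot{\mathbb D}Q+\mathbb D\big(\nu\Delta Q-V_t\partial_YQ+\Delta S+\Delta(G^2+\kappa G^3)\big). \tag{4.7}$$

**Step 2: equivalence of norms.** For any tempered $\mathfrak m$ and any divergence-free $G$,
$$\|\mathfrak m\mu\Delta(G^2+\kappa G^3)\|+\|\mathfrak mMG^3\|\approx_R\|\mathfrak m\mathbf MG\|. \tag{4.8}$$
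To see this, put $q_G=V_y(G^2+\kappa G^3)$. Since $\mu|\xi|^2\approx_RM(1+|\eta|/K)$, the left side is equivalent to
$$\|\mathfrak mMK^{-1}\partial_Yq_G\|+\|\mathfrak mMG^\perp\|.$$
By (2.1), we may replace $\partial_Yq_G$ in this expression by $\partial_xG^1$. This gives (4.8).

We also have $\|\mathfrak m\mathbf M\mathbb PF\|\lesssim\|\mathfrak m\mathbf MF\|$, because
$$\|\mathfrak mM\nabla\Delta^{-1}\operatorname{div}F\|\lesssim\|\mathfrak mM|k||\xi|^{-1}F^1\|+\|\mathfrak mMF^\perp\| .$$
The term $u\cdot\nabla w$ involves only $u^\perp$. By (4.4), $\iota|\xi|\lesssim\nu^\delta\mathfrak d^2$. Hence
$$\|\mathfrak d^{-1}\mathbf MG\|\lesssim\|\mathfrak d^{-1}\mathbf MF\|+\nu^\delta\|\mathfrak d\mathbf Mu\|. \tag{4.9}$$

**Step 3: three energy inequalities.** Put
$$X_1=\mu Q,\qquad X_2=Mu^3,\qquad X_3=\tilde\mu\,\mathbb DQ,$$
$$\mathcal G_i=\|(|k|/\rho)^{1/2}X_i\|^2,\qquad\mathcal V_i=\nu\||\xi|X_i\|^2,\qquad\mathcal D=\mathcal G_1+\mathcal G_2+\mathcal V_1+\mathcal V_2,$$
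$$\ell=\|1_{|\xi|\le R}X_1\|^2,\qquad\mathcal F=\|\mathfrak d^{-1}\mathbf MG\|\,\|\mathfrak d\mathbf Mu\|.$$
In this step, constants depend on $R$ only where indicated, and $o(1)$ refers to $\nu\to0$ with $R$ fixed.

By (4.8), every term containing $G$ contributes at most $C_R\mathcal F$. By (4.4),
$$\iota\||\xi|X_i\|\|X_j\|=o(1)\mathcal D\qquad(i,j\in\{1,2\}).$$
This bounds the error in Lemma 2, and the terms containing $V_t$, $\dot{\mathbb D}$ or $\kappa_t-\nu\Delta\kappa$. The terms $3\nu^{1+3\delta}\eta^2$ in (4.3) also contribute $o(1)\mathcal D$. We now estimate the remaining terms.

*Equation (4.5).* Since $B$ has order $-2$,
$$|\langle\mu\partial_xBQ,X_1\rangle|\le C\||k|^{1/2}|\xi|^{-1}X_1\|^2\le CR^{-1}\mathcal G_1+C\ell .$$
Since $\mu|\xi|\le M/R$,
$$\nu|\langle\mu\Delta(\nabla\kappa\cdot\nabla u^3),X_1\rangle|\le C\nu\|\mu|\xi|^2u^3\|\,\||\xi|X_1\|\le CR^{-1}(\mathcal V_1\mathcal V_2)^{1/2}.$$
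For large $R$, Lemma 2 and (4.3) therefore give
$$\tfrac12\tfrac d{dt}\|X_1\|^2+\tfrac\delta2\mathcal G_1+c_1\mathcal V_1+\tfrac\delta R\|\Upsilon^{1/2}X_1\|^2\le\tfrac{C_2}R(\mathcal V_1\mathcal V_2)^{1/2}+C_R(\ell+\mathcal F)+o(1)\mathcal D. \tag{4.10}$$

*Equation (4.6).* The pressure term is $\partial_x$ times an operator of order $-3$ applied to $Q$. Its contribution is at most
$$C\Big\|\Big(\frac{|k|}\rho\Big)^{1/2}\frac{K_R\rho^2}{|\xi|^3}X_1\Big\|\,\mathcal G_2^{1/2}.$$
For $|\xi|\ge R$ we have $K_R\rho^2\le3|\xi|^3$. Thus
$$\tfrac12\tfrac d{dt}\|X_2\|^2+\tfrac\delta2\mathcal G_2+c_1\mathcal V_2+\tfrac\delta R\|\Upsilon^{1/2}X_2\|^2\le C_3\mathcal G_1+C_R(\ell+\mathcal F)+o(1)\mathcal D. \tag{4.11}$$

*Equation (4.7).* Here we use (2.4) and treat viscosity as an error. Put $\mathcal V'=\nu\||\xi|\rho^{-\delta/2}X_1\|^2$. Since $\mathbb D$ has order $0$, the viscous terms contribute at most $C\mathcal V'+C(\mathcal V'\mathcal V_2)^{1/2}$. Splitting at $|\xi|=\nu^{-1/4}$ and using (4.4),
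$$\mathcal V'\le\nu^{\delta/4}\mathcal V_1+\nu^{1/2}\|X_1\|^2=o(1)\mathcal D .$$
Since $\mathbb D^{-1}$ has order $0$,
$$\ell\le C_R\|(|k|/\rho)^{1/2}\tilde\mu Q\|^2\le C_R\,\mathcal G_3 .$$
Hence, for some $c_R>0$,
$$\tfrac12\tfrac d{dt}\|X_3\|^2+c_R\ell\le C_R\mathcal F+o(1)\mathcal D. \tag{4.12}$$

**Step 4: conclusion.** Let $\mathcal E=\|X_1\|^2+\lambda_2\|X_2\|^2+\lambda_3\|X_3\|^2$. Choose the parameters in this order:

1. $\lambda_2=\delta/(4C_3)$;
2. $R$ large, with $C_2/R\le c_1\lambda_2^{1/2}$;
3. $\lambda_3$ large enough to absorb the terms $C_R\ell$;
4. $\nu$ small enough to absorb the terms $o(1)\mathcal D$.

By (4.8) and (4.10)–(4.12), we have $\mathcal E\approx\|\mathbf Mu\|^2$ and
$$\dot{\mathcal E}+c\|\mathfrak d_0\mathbf Mu\|^2\le C\mathcal F .$$
By (4.4), for small $c_*$ this implies $\frac d{dt}(\mathsf e^2\mathcal E)+\frac c2\|\mathsf e\,\mathfrak d_0\mathbf Mu\|^2\le C\mathsf e^2\mathcal F$. Integrate in time. Since $\langle t\rangle^{-1-\delta}$ is integrable and $M|_{t=0}\lesssim\langle\xi\rangle^{\sigma+2}$,
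$$\|u\|_{\mathcal X}^2\lesssim\|u(0)\|_{H^{\sigma+2}}^2+\|\mathsf e\,\mathfrak d^{-1}\mathbf MG\|_{L^2L^2}\|u\|_{\mathcal X}.$$
Now apply (4.9). ∎

## 5. The mean flow

Norms in this section are taken in the physical variables. Write $\bar v-v_*=(\theta,\omega)$ and $w=\nu w_*+\omega$. Then
$$\begin{aligned}\partial_t\omega-\nu\Delta\omega+\mathbb P(w\cdot\nabla\omega+\nu\,\omega\cdot\nabla w_*)&=\mathcal R^\perp,\\ \partial_t\theta-\nu\Delta\theta+w\cdot\nabla\theta+\omega\cdot\nabla V_*&=\mathcal R^1,\end{aligned} \tag{5.1}$$
where $\mathcal R=-\mathbb P\operatorname{div}\overline{v_\neq\otimes v_\neq}$. The difference $v_s-v_*$ solves the same system with $\mathcal R=0$.

**Lemma 6.** *For each integer $j\ge3$ there are $a_j,C_j>0$ with the following property. Let $0<b\le a_j$ and $r\ge b\nu$, and assume that either $r=b\nu$ or $T\le b/r$. If*
$$\|\theta(0)\|_{H^j}\le b,\qquad\|\omega(0)\|_{H^j}\le r,\qquad\int_0^T\|\mathcal R\|_{H^j}dt\le b\nu,$$
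*then $\|\theta\|_{H^j}\le C_jb$ and $\|\omega\|_{H^j}\le C_jr$ on $[0,T]$.*

*Proof.* The usual energy estimates give
$$\begin{aligned}\tfrac d{dt}\|\omega\|_{H^j}&\lesssim(\nu+\|\omega\|_{H^j})\|\omega\|_{H^j}+\|\mathcal R\|_{H^j},\\ \tfrac d{dt}\|\theta\|_{H^j}&\lesssim(\nu+\|\omega\|_{H^j})\|\theta\|_{H^j}+\|\omega\|_{H^j}+\|\mathcal R\|_{H^j}.\end{aligned} \tag{5.2}$$
If $T\le b/r$, then $\nu T\le1$, and Gronwall's inequality with a continuity argument proves the claim.

Now let $r=b\nu$. Use the time $\tau=\nu t$ and the unknown $\tilde\omega=\omega/\nu$. The viscosity becomes $1$, and the new force $\tilde{\mathcal R}=(\mathcal R^1/\nu,\mathcal R^\perp/\nu^2)$ satisfies $\int\|\tilde{\mathcal R}\|_{H^j}d\tau\le b$.

For a function $\chi(y,z)$ with $z$-average $\chi_0$, write
$$\tilde\omega\cdot\nabla\chi=\tilde\omega^y\chi_0'+\operatorname{div}\big((\chi-\chi_0)\tilde\omega\big).$$
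The $y$-component $\tilde\omega^y$ has zero $z$-average, because $\tilde\omega\in L^2$ is divergence free. Poincaré's inequality in $z$ gives
$$|\langle\tilde\omega\cdot\nabla\chi,\psi\rangle|\lesssim\|\chi_y\|_\infty\|\nabla\tilde\omega\|\min(\|\psi\|,\|\nabla\psi\|)+\|\chi_z\|_\infty\|\tilde\omega\|\|\nabla\psi\|.$$
Apply this to the components of $w_*$ and to $V_*$. We get
$$\tfrac d{d\tau}\|\tilde\omega\|^2+\|\nabla\tilde\omega\|^2\lesssim\|\nabla w_*\|_\infty^2\|\tilde\omega\|^2+\|\tilde{\mathcal R}\|\|\tilde\omega\|,$$
$$\tfrac d{d\tau}\|\theta\|^2\lesssim\|\nabla\tilde\omega\|^2+\|\partial_zV_*\|_\infty^2\|\tilde\omega\|^2+\|\tilde{\mathcal R}\|\|\theta\|.$$
By (H2), $\|\tilde\omega\|+\|\theta\|\lesssim b$.

Let $\mathcal Z=\|(\theta,\tilde\omega)\|_{H^j}$. As long as $\mathcal Z\le1$,
$$\tfrac d{d\tau}\mathcal Z^2+2\|\nabla(\theta,\tilde\omega)\|_{H^j}^2\le C\mathcal Z^2+2\mathcal Z\|\tilde{\mathcal R}\|_{H^j}.$$
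Interpolation with the $L^2$ bound gives $\frac d{d\tau}\mathcal Z^2+\mathcal Z^2\le Cb^2+2\mathcal Z\|\tilde{\mathcal R}\|_{H^j}$. Hence $\sup\mathcal Z\lesssim b$, which closes the argument for small $b$. ∎

**Admissibility.** In Lemma 6, suppose in addition that $j=m+4$, $r\le\nu^\gamma$, $\delta<\gamma-\frac23$ and $\|\mathcal R(t)\|_{H^j}\le\nu$. By (5.1), $V=V_*+\theta$ satisfies $\|V_t\|_{C^m}+\|w\|_{C^m}\lesssim\nu^\gamma=o(\iota)$. By (H3) and Lemma 4(a), the flow is then $m$-admissible at time $t$, provided $b$ and $\nu$ are small.

**Choice of constants.** We may assume $m_\sigma\ge\sigma+5$. Set
$$j_0=m_0+4,\qquad\sigma=j_0+1,\qquad N=m_\sigma+4 .$$
Choose $a$ so small that Lemma 6 and the admissibility statement apply for $b\le3a$ and $j\in\{j_0,N\}$, and so that $3C_{j_0}a\le\frac14$. Next choose $\delta$ small compared with $\alpha$. Take a single $c_*$ that works in Proposition 5 for both indices $0$ and $\sigma$. Choose $\nu_0$ last.

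## 6. Proof of Theorem 1: times $t\le\Lambda$

Put $\varepsilon=\nu^\gamma$. We write $X\lessapprox X'$ if $X\le C\nu^{-C'\delta}X'$ with $C'$ absolute. By the choice of $\delta$, any quantity that is $\lessapprox\nu^{-2/3}\varepsilon$ tends to zero with $\nu$.

By Section 5 with $j=N$, the flow $v_s=(V,w)$ is $m_\sigma$-admissible on $[0,\Lambda]\subset[0,T_*)$. We use its adapted coordinates, and put $u=v-v_s$ and $q=u\cdot\nabla V$. Then $\bar u(0)=0$, and $u_\neq=v_\neq$ solves (4.1) with $F=-(u\cdot\nabla u)_\neq$.

The weights $A$, $K_R$ and $\rho$ also make sense for $k=0$. Define
$$\mathcal N[u]=\|\langle k\rangle Au^1\|+\|\langle K\rangle Au^\perp\|,\qquad\mathcal N_\neq=\mathcal N[u_\neq],\qquad\mathcal N_0=\mathcal N[\bar u],$$
$$\mathcal N=\mathcal N_\neq+\mathcal N_0,\qquad\mathcal N_r=\|\langle l\rangle\langle\xi\rangle^{\sigma-1}\bar u^\perp\| .$$
By (4.2), $\mathcal N_\neq\lessapprox\|\mathbf Mu_\neq\|$. Using (2.1) to estimate $\partial_Yq$, we find
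$$\||\xi|Aq_\neq\|\lesssim\mathcal N_\neq,\qquad\|\mathfrak d|\xi|Aq_\neq\|\lessapprox\|\mathfrak d\mathbf Mu_\neq\|,\qquad\|A\bar q\|\lesssim\mathcal N_r. \tag{6.1}$$
We have $A(\xi_1+\xi_2)\lesssim A(\xi_1)+A(\xi_2)$ and $\|\hat f\|_{L^1}\lesssim\|Af\|$. Hence $\|Af\|$, $\|\langle k\rangle Af\|$ and $\|\langle K\rangle Af\|$ are algebra norms, uniformly in $t$.

Assume that on $[0,T]\subset[0,\Lambda]$
$$\|u_\neq\|_{\mathcal X}\le2C_1\varepsilon,\qquad\mathcal N_0\le\varepsilon,\qquad\mathcal N_r\le\nu^{1/3}\varepsilon. \tag{6.2}$$
This holds for small $T$. It implies $\mathcal N+\mathsf e\,\mathcal N_\neq\lessapprox\varepsilon$. We shall improve all three bounds.

### The waves

We claim that
$$\|\mathsf e\,\mathfrak d^{-1}\mathbf M(u\cdot\nabla u)_\neq\|_{L^2L^2}\lessapprox\nu^{-2/3}\varepsilon^2. \tag{6.3}$$
By (2.2), $u\cdot\nabla u=F_{\rm tan}+\partial_Y(qu)$, where
$$F_{\rm tan}=\partial_x(u^1u)+\partial_Z(u^3u)-(\zeta\cdot u^\perp)u .$$
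We have $M\lessapprox A(K+\varphi)$ and $\mathfrak d\ge\nu^{1/2}|\xi|$. Together with (4.2), this gives
$$\|\mathfrak d^{-1}\mathbf M(u\cdot\nabla u)_\neq\|\lessapprox\nu^{-1/2}\big(\|A\Theta(F_{\rm tan})_\neq\|+\|AK\Theta(qu)_\neq\|\big)+\Lambda^2\|\mathfrak d^{-1}|k|A(qu)_\neq\| .$$

In the bracket, products containing $u^1$ carry at most the weight $\langle k\rangle A$, thanks to the factor $|k|/K$ in $\Theta$. All other products carry at most $\langle K\rangle A$. In each product at least one factor has $k\ne0$. So the bracket is $\lesssim\mathcal N\mathcal N_\neq$. Its contribution to (6.3) is
$$\lessapprox\nu^{-1/2}\Lambda^{1/2}\varepsilon^2\lessapprox\nu^{-2/3}\varepsilon^2 .$$

Since $\Lambda^2\lessapprox\nu^{-2/3}$, it remains to show
$$\|\mathsf e\,\mathfrak d^{-1}|k|A(qu)_\neq\|_{L^2L^2}\lessapprox\varepsilon^2. \tag{6.4}$$
Write $(qu)_\neq=\bar q\,u_\neq+(q_\neq u)_\neq$. By (4.4) and (6.1), the first term contributes
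$$\lesssim\nu^{-1/6}\Lambda^{1/2}\sup_t(\mathcal N_r\,\mathsf e\,\mathcal N_\neq)\lessapprox\varepsilon^2 .$$

In the second term, let $q_\neq$ have frequency $\xi_1$ and $u$ have frequency $\xi_2$. Then $\xi=\xi_1+\xi_2$, $k_1\ne0$, and
$$|k|A(\xi)\lesssim|k_1|\langle k_2\rangle\big(A(\xi_1)+A(\xi_2)\big).$$

*The part with $A(\xi_2)$.* For $k_1\ne0$ we have $\langle t\rangle\lesssim|\xi_1|\langle\eta_1+k_1t\rangle$. Since $\sigma\ge6$, (6.1) gives
$$\|q_\neq\|+\||k|\hat q_\neq\|_{L^1}\lesssim\langle t\rangle^{-1}\mathcal N_\neq. \tag{6.5}$$
Use $\mathfrak d^{-1}\le\langle t\rangle^{(1+\delta)/2}$ and Young's inequality. The $L^2$ norm of this part is $\lesssim\langle t\rangle^{(\delta-1)/2}\mathcal N_\neq\mathcal N$. Its contribution to (6.4) is $\lessapprox\Lambda^{\delta/2}\varepsilon^2\lessapprox\varepsilon^2$.

*The part with $A(\xi_1)$.* Keep only the term $n=k_2$ in $\Upsilon(\xi)$. Since $\eta+k_2t=\eta_1+(\eta_2+k_2t)$,
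$$\mathfrak d(\xi)^{-1}\lesssim|k_1|^{-1/2}|\xi_1|^{(1+\delta)/2}\,\langle k_2\rangle^{3/2}\langle\eta_2+k_2t\rangle .$$
By Young's inequality, the $L^2$ norm of this part is at most a constant times
$$\big\||k|^{1/2}|\xi|^{(1+\delta)/2}Aq_\neq\big\|\ \big\|\langle k\rangle^{5/2}\langle\eta+kt\rangle\hat u\big\|_{L^1}.$$
The second factor is $\lesssim\mathcal N$, because $\sigma>5$. For the first factor, note that
$$|k||\xi|^{\delta-1}\le\nu^{-\delta}|k|/|\xi|+\nu|\xi|^2\le\nu^{-\delta}\mathfrak d^2,$$
as one sees by separating $|\xi|\le\nu^{-1}$ from $|\xi|>\nu^{-1}$. By (6.1), the first factor is $\lessapprox\|\mathfrak d\mathbf Mu_\neq\|$. The contribution to (6.4) is therefore $\lessapprox\varepsilon\|u_\neq\|_{\mathcal X}\lessapprox\varepsilon^2$.

This proves (6.4) and (6.3). Proposition 5 now gives $\|u_\neq\|_{\mathcal X}\le(C_1+o(1))\varepsilon$.

### The averages

The averages have zero initial data and solve
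$$L\bar u^\perp=-\mathbb P\big(w\cdot\nabla\bar u^\perp+\bar u^\perp\cdot\nabla w+\operatorname{div}\overline{u^\perp\otimes u^\perp}\big),$$
$$L\bar u^1=-w\cdot\nabla\bar u^1-\bar q-\operatorname{div}\overline{u^\perp u^1}.$$
Apply Lemma 2 with time-independent weights. The terms containing $w$, and the error in that lemma, are bounded by
$$C\iota\|\langle\xi\rangle X\|\|X\|\le\tfrac{c_1}2\nu\||\xi|X\|^2+C(\iota+\iota^2/\nu)\|X\|^2 .$$
Since $(\iota+\iota^2/\nu)\Lambda\le2\nu^\delta$, Gronwall's inequality costs only a constant. Thus each remaining source $f$ contributes to $\sup\|X\|$ at most a constant times either
$$\|\mathfrak mf\|_{L^1L^2}\qquad\text{or}\qquad\nu^{-1/2}\|\langle\xi\rangle^{-1}\mathfrak mf\|_{L^2L^2},$$
whichever we choose.

The algebra property gives
$$\|\langle l\rangle\langle\xi\rangle^\sigma\overline{u^\perp\otimes u^\perp}\|+\|\langle\xi\rangle^\sigma\overline{u^\perp u^1}\|\lesssim\mathcal N^2 .$$
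Take $\mathfrak m=K_R\rho^{\sigma-1}$ for $\bar u^\perp$, and use the first bound. Then
$$\sup\mathcal N_r\lesssim\Lambda\sup\mathcal N^2\lessapprox\nu^{-1/3}\varepsilon^2 .$$
Next take $\mathfrak m=K_R\rho^\sigma$ for $\bar u^\perp$ and $\mathfrak m=\rho^\sigma$ for $\bar u^1$. Use the first bound and (6.1) for $\bar q$, and the second bound for the quadratic terms. Then
$$\sup\mathcal N_0\lesssim\Lambda\sup\mathcal N_r+\nu^{-1/2}\Lambda^{1/2}\sup\mathcal N^2\lessapprox\nu^{-2/3}\varepsilon^2 .$$
Both estimates improve (6.2) by a factor $\lessapprox\nu^{-2/3}\varepsilon$.

Hence the solution exists on $[0,\Lambda]$ and satisfies (6.2) there.

### Consequences

We have $v_\neq\cdot\nabla\bar v^1=q_\neq+u_\neq\cdot\nabla\bar u^1$ and $\langle t\rangle\|\nabla\bar u^1\|_{L^\infty}\lesssim\Lambda\varepsilon\le1$. So (6.5) gives (1.3) for $t\le\Lambda$.

Since $A\approx\langle\xi\rangle^\sigma$ on $k=0$, we have $\|\mathcal R\|_{H^{j_0}}\lesssim\mathcal N_\neq^2$. Also $\langle\xi\rangle^\sigma\lesssim\langle t\rangle^\sigma A$. Therefore
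$$\int_0^\Lambda\|\mathcal R\|_{H^{j_0}}dt\lessapprox\nu^{-1/3}\varepsilon^2,\qquad\|v_\neq(t)\|_{H^\sigma}\le\nu^{-C}\mathsf e(t)^{-1}\quad(t\le\Lambda). \tag{6.6}$$

## 7. Proof of Theorem 1: times $t\ge\Lambda$

The number $\mathsf e(\Lambda)=\exp(c_*\nu^{-\delta})$ exceeds every fixed power of $\nu^{-1}$ for small $\nu$. So polynomial losses in $\nu$ are now harmless. We linearize about the true mean flow $\bar v$.

Assume that, for some $T\in[\Lambda,T_*)$,
$$\|v_\neq(t)\|_{H^\sigma}\le\mathsf e(t)^{-2/3}\qquad\text{on }[\Lambda-1,T]. \tag{7.1}$$
By (6.6), this holds with strict inequality when $T=\Lambda$. It implies $\|\mathcal R\|_{H^{j_0}}\lesssim\mathsf e^{-4/3}$ on this interval. Hence
$$\int_0^T\|\mathcal R\|_{H^{j_0}}dt\lessapprox\nu^{2\gamma-1/3}. \tag{7.2}$$

Apply Lemma 6 with $j=j_0$. In case (i), take
$$b=\|\bar d_0^1\|_{H^N}+r/\nu+\nu^{2\gamma-4/3-\alpha}\le3a,$$
with $b\nu$ in place of $r$. In case (ii), take $b=a$. This gives the bounds on $\bar d$ stated in Theorem 1, on $[0,T]$. It also shows that $\bar v$ is $m_0$-admissible on $[\Lambda,T]$, and that $\|d\|_{H^3}\le1$ on $[\Lambda-1,T]$.

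For every $j$, the standard energy estimate for $d$ is
$$\tfrac d{dt}\|d\|_{H^j}^2+2\nu\|\nabla d\|_{H^j}^2\le C_j(1+\|\nabla d\|_{L^\infty})\|d\|_{H^j}^2 .$$
Applied successively on subintervals of $[t-1,t]$, it gains one derivative at a time at the cost of a factor $C\nu^{-1/2}$. Thus
$$\|d(t)\|_{H^{4\sigma}}\le\nu^{-C}\qquad(\Lambda\le t\le T). \tag{7.3}$$

Now apply Proposition 5 with index $0$, initial time $\Lambda$, background $\bar v$, and $F=-(v_\neq\cdot\nabla v_\neq)_\neq$. For this index, (4.2) gives $\|f\|\lessapprox\|\mathbf Mf\|$ and $\|\mathfrak d^{-1}\mathbf MF\|\lessapprox\nu^{-1/2}\|F\|$. By (7.1), $\|F\|\lesssim\mathsf e^{-4/3}$. Using (6.6), we obtain
$$\mathsf e(t)\|v_\neq(t)\|_{L^2}\le\nu^{-C}\Big(\mathsf e(\Lambda)\|v_\neq(\Lambda)\|_{H^2}+\|\mathsf e^{-1/3}\|_{L^2(\Lambda,\infty)}\Big)\le\nu^{-C'} .$$
Interpolation with (7.3) yields
$$\|v_\neq(t)\|_{H^\sigma}\le\nu^{-C}\mathsf e(t)^{-3/4}\le\tfrac12\mathsf e(t)^{-2/3}\qquad(\Lambda\le t\le T).$$

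This improves (7.1). So the solution exists and satisfies (7.1) up to $T_*$. For $t\ge\Lambda$ we have $C\langle t\rangle\mathsf e^{-2/3}\le\varepsilon\,\mathsf e^{-1/2}$. This proves (1.3) with $c=c_*/2$.

It remains to compare $\bar v$ with $v_s$ in case (ii). There $T_*\le\nu^{-1}$ and $T_*\|\nabla v_s^\perp\|_{L^\infty}\lesssim1$. The $L^2$ energy estimate for the difference, first for the rolls and then for the first component, gives
$$\|\bar v^\perp-v_s^\perp\|\lesssim\int_0^{T_*}\|\mathcal R\|\,dt,\qquad\|\bar v^1-v_s^1\|\lesssim(1+T_*)\int_0^{T_*}\|\mathcal R\|\,dt .$$
By (7.2), both are $\lessapprox\nu^{2\gamma-4/3}$. This completes the proof of Theorem 1. ∎

**Optimality of the roll threshold.** Let $\bar d_0=(0,r\omega_\sharp)$ with $\nu\le r\le\nu^\gamma$. Here $\omega_\sharp$ is a fixed divergence-free field with $\|\omega_\sharp\|_{H^N}=1$ and $\omega_\sharp\cdot\nabla V_*(0)\ne0$.

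For $v_s$ and $t\le a/r$, (5.1) and (5.2) give $\|\theta\|_{H^3}\lesssim rt$ and $\|\omega-r\omega_\sharp\|\lesssim r^2t$. Substituting in the equation for $\theta$,
$$\theta(t)=-rt\,\omega_\sharp\cdot\nabla V_*(0)+O_{L^2}\big((rt)^2\big).$$
When $rt$ equals a small fixed constant, $\|\theta\|$ is bounded below independently of $\nu$. By Theorem 1(ii), the same is true of $\|\bar d^1\|$, for every choice of waves of size $\nu^\gamma$. So the factor $r/\nu$ in Theorem 1(i) cannot be replaced by $r/\nu^{\gamma'}$ with $\gamma'<1$, and rolls of size $\nu^{\gamma'}$, $\frac23<\gamma'<1$, drive the solution a fixed distance from $v_*$.
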